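\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathrsfs}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\spe}{\operatorname{sp}}
\newcommand{\Cut}{\operatorname{Cut}}
\newcommand{\perf}{\mathrm{perf}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\cc}{{\mathfrak c}}
\newcommand{\dd}{{\mathfrak d}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\pone}{{\mathbb P}^1}
\newcommand{\D}{{\mathscr D}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}
\newtheorem{remintro}[thmintro]{Remark}
\numberwithin{equation}{section}

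\title[$R$--equivalence on homogeneous spaces]{$R$--equivalence on homogeneous spaces:\\ compactifications and specialization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a homogeneous space of a connected linear algebraic group over a perfect field, with smooth stabilizers, has the same $R$--equivalence classes as any of its smooth projective compactifications. The proof rests on a specialization theorem for $R$--equivalence that needs no proper model and allows wild ramification. The same theorem applies to torsors under a finite group over an arbitrary valued field. As a consequence, if Noether's problem for a finite group $H$ has a positive answer over $\Q$, then any two $H$--torsors over any field, of any characteristic, are $R$--equivalent.
\end{abstract}

\maketitle

\section{Introduction}
Suppose $k$ is a field and $X$ is a $k$--variety. Two points of $X(k)$ are \emph{directly $R$--equivalent} if they are the values at $0$ and $1$ of a rational map $\pone_k\dashrightarrow X$ defined at these two points. Write $X(k)/R$ for the quotient of $X(k)$ by the equivalence relation so generated. If $X^c$ is a smooth projective compactification of $X$, there is a comparison map
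\begin{equation}\label{eqn:comparison}
X(k)/R\longrightarrow X^c(k)/R.
\end{equation}

When $X$ is a homogeneous space, the two sides of \eqref{eqn:comparison} are studied by different means. The left side is accessible through Galois cohomology: if $X=GL_n/H$, it is the set $H^1(k,H)/R$ of $H$--torsors up to deformation along open subsets of the line. The right side is the one to which deformation theory and $\A^1$--homotopy theory apply. To compare them, one has to move a chain of rational curves off the boundary of $X^c$ without enlarging $k$. If $k$ is a large field, e.g., a local field, Koll\'ar does this by smoothing the chain \cite{KollarLocal,KollarSpec}. Over a number field or a function field, the space of smoothings is not known to have enough rational points.

Colliot-Th\'el\`ene and Sansuc proved that \eqref{eqn:comparison} is bijective for tori \cite{CTS}, and Gille extended their theorem to reductive groups in characteristic different from $2$ \cite{GilleSpec}. For a general homogeneous space over a perfect field, Florence proved that the source of \eqref{eqn:comparison} is non-empty whenever the target is \cite{Florence}. Our goal is to settle the comparison problem for homogeneous spaces.

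\begin{thmintro}[See Theorem~\ref{thm:compactification}]\label{thmintro:compactification}
Suppose $k$ is a perfect field, and $X$ is a homogeneous space with smooth stabilizers under a connected linear $k$--group. For every smooth projective compactification $X^c$ of $X$, the map
\[
X(k)/R\longrightarrow X^c(k)/R
\]
is a bijection.
\end{thmintro}

\begin{remintro}
The stabilizers need not be connected or reductive, and in characteristic $0$ the theorem applies to every homogeneous space of a connected linear group. For connected stabilizers, Colliot-Th\'el\`ene and Kunyavski\u{\i} obtained lower bounds for $X^c(k)/R$ \cite{CTK}. Pirani later obtained such bounds for $X(k)/R$, and showed that this set is a birational invariant among homogeneous spaces \cite[\S 3]{Pirani}. To our knowledge, Theorem~\ref{thmintro:compactification} was not previously known even for $k=\Q$ and $X=GL_n/H$ with $H$ an arbitrary finite group.
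\end{remintro}

We deduce Theorem~\ref{thmintro:compactification} from a specialization statement.

\begin{thmintro}[See Theorem~\ref{thm:homogeneoussp} and Corollary~\ref{cor:laurent}]\label{thmintro:homogeneoussp}
Let $k$ and $X$ be as in \textup{Theorem~\ref{thmintro:compactification}}. If $\O$ is a valuation ring containing $k$, with residue field $k$ and fraction field $K$, then there is a map $X(K)/R\to X(k)/R$ compatible with reduction on $X(\O)$. In particular,
\[
X(k)/R\longrightarrow X(k((t)))/R
\]
is injective. It is bijective if $X$ has a smooth projective compactification, e.g., if $k$ has characteristic $0$.
\end{thmintro}

For finite groups, the method works in mixed characteristic and with any residue field.

\begin{thmintro}[See Theorem~\ref{thm:finite}]\label{thmintro:finite}
Suppose $H$ is a finite group and $\O$ is a valuation ring with fraction field $K$ and residue field $k$. There is a canonical map
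\[
H^1(K,H)/R\longrightarrow H^1(k,H)/R
\]
compatible with reduction of torsors over $\O$. It is bijective if $\O$ is Henselian and contains a field.
\end{thmintro}

\begin{remintro}
Specialization of $R$--equivalence is known for projective schemes over discrete valuation rings (see \cite{KollarSpec}) and for reductive group schemes; for the latter see Gille \cite{GilleSpec}, the appendix of \cite{CTHHKPS}, and Gille--Stavrova \cite{GilleStavrova}. The sets $H^1(K,H)/R$ for local and Henselian fields $K$ were studied by Gille \cite{GilleCovers} and Moret-Bailly \cite{MoretBailly}. In Theorem~\ref{thmintro:finite} the characteristic of $k$ may divide the order of $H$. In that case we know of no smooth projective model of $GL_n/H$ in general, and a Galois cover of $\pone_K$ can have inseparable reduction.
\end{remintro}

Theorem~\ref{thmintro:finite} transports information about Noether's problem from characteristic $0$ to characteristic $p$. Write $K(H)$ for the field of invariants $K(x_h:h\in H)^H$.

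\begin{thmintro}[See Corollary~\ref{cor:noether}]\label{thmintro:noether}
Suppose $H$ is a finite group. If $\Q(H)$ is retract rational over $\Q$, e.g., if it is purely transcendental, then $H^1(F,H)/R$ is a single point for every field $F$. If $\mathbb C(H)$ is retract rational over $\mathbb C$, the same holds for every field $F$ containing $\overline{\mathbb F}_p$, for any prime $p$.
\end{thmintro}

\begin{remintro}
We do not prove that retract rationality itself specializes. We also do not treat general homogeneous spaces over imperfect fields. There, Scavia has shown that $G(k)/R\to G(k((t)))/R$ can fail to be surjective for a connected linear group $G$ \cite{Scavia}.
\end{remintro}

The proofs build on an idea of Florence \cite{Florence}: a point of $X$ with values in a valued field can be made integral by a totally ramified extension followed by a translation. Reducing it, we obtain a ``limit'' in $X(k)$. Two things must then be shown. First, the $R$--equivalence class of the limit does not depend on the extension. For this we join any two totally ramified extensions by a family parameterized by a line (Proposition~\ref{prop:interpolation}). Second, $R$--equivalent points have $R$--equivalent limits. For this we follow the limit of a point of $X(K(s))$ along the segment of monomial valuations that joins $s=0$ to $s=\infty$. The limit is locally constant on this segment except at Gauss valuations, where it moves along a rational curve over $k$. Both steps are carried out once, for an arbitrary group action satisfying two axioms (Theorem~\ref{thm:formal}).

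\subsubsection*{Dependency of sections/prerequisites}
Section~\ref{sec:general} uses only valuation theory. Beyond standard ramification theory, for which see \cite{EnglerPrestel}, it needs Kuhlmann's stability theorem and Temkin's inseparable local uniformization. Section~\ref{sec:homogeneous} checks the two axioms for homogeneous spaces, using the structure theory of linear groups and Florence's theorem. Section~\ref{sec:applications} contains the proofs of the theorems above; two theorems of Koll\'ar enter in Section~\ref{ss:compactifications}. The results on finite groups do not depend on Section~\ref{sec:homogeneous}. Each outside result is stated where it is first needed.

\subsubsection*{Preliminaries/Notation}
Linear groups over a field are assumed smooth. For a field $F$, we write $\Gal(F)$ for its absolute Galois group, $F^{\perf}$ for its perfect closure, and $\Lambda_F$ for the semilocal ring of $\A^1_F$ at $\{0,1\}$. If $\Phi$ is a functor from $F$--algebras to sets, then $\Phi(F)/R$ is the coequalizer of the two evaluation maps $\Phi(\Lambda_F)\rightrightarrows\Phi(F)$. This applies to schemes and to $H^1(-,H)$. If $X=GL_n/H$, then $GL_n(B)\backslash X(B)=H^1(B,H)$ for every semilocal ring $B$ over the base. Since $GL_n$ is open in an affine space, it follows that
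\begin{equation}\label{eqn:torsors}
(GL_n/H)(F)/R=H^1(F,H)/R.
\end{equation}

Valuations have arbitrary rank and may be trivial. We write $\O_F$ and $\m_F$ for the valuation ring and maximal ideal of a valued field $F$. If $X$ is separated, we view $X(\O_F)$ as a subset of $X(F)$ and write $\bar x$ for the reduction of $x\in X(\O_F)$. The \emph{Gauss valuation} on $F(\lambda)$ is the unique extension of the valuation of $F$ for which $\lambda$ is a unit with transcendental residue; we denote that residue by $\lambda$ as well.

We will use the following remark about composite valuations. Suppose $\O'$ is a valuation ring, $\bar\O$ is a valuation ring of its residue field, and $\O''\subset\O'$ is the preimage of $\bar\O$. Then
\begin{equation}\label{eqn:composite}
\text{a point of $X(\O')$ whose reduction lies in $X(\bar\O)$ belongs to $X(\O'')$.}
\end{equation}
Indeed, an affine open subset of $X$ containing the image of the closed point of $\Spec\bar\O$ also contains the image of $\Spec\O'$, and for affine $X$ the assertion is clear.

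\section{Some general specialization results}\label{sec:general}
In this section we prove an abstract specialization theorem, Theorem~\ref{thm:formal}. Sections~\ref{ss:hulls} and \ref{ss:monomial} supply the valuation theory, and Section~\ref{ss:approximation} supplies the rational curves over the residue field.

\subsection{Inertia-free fields}\label{ss:hulls}
The following fields play the role that Puiseux series play in characteristic $0$.

\begin{defn}
A valued field $M$ with residue field $\kappa$ is \emph{inertia-free} if it is Henselian, $M$ and $\kappa$ are perfect, the value group is divisible, and $\Gal(M)\to\Gal(\kappa)$ is an isomorphism. A \emph{hull} of a valued field $F$ is an inertia-free algebraic extension of $F$ whose residue field is the perfect closure of that of $F$.
\end{defn}

The next lemma is well known; compare Kuhlmann--Pank--Roquette \cite{KPR}.

\begin{lem}\label{lem:hull}
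Every valued field has a hull.
\end{lem}

\begin{proof}
Extend the valuation of $F$ to $\bar F$, and let $M\subset\bar F$ be maximal among the extensions of $F$ with purely inseparable residue field extension. By maximality $M$ is Henselian and perfect. If its value group were not divisible, or if its residue field $\kappa$ were not perfect, we could enlarge $M$ by adjoining a root of a suitable element. Hence the inertia group of $M$ is trivial if $\kappa$ has characteristic $0$, and is a pro-$p$--group if $\kappa$ has characteristic $p$. In the second case $\Gal(\kappa)$ has $p$--cohomological dimension at most $1$, so $\Gal(M)\to\Gal(\kappa)$ has a section \cite[I \S 3.4 and II \S 2.2]{Serre}. The fixed field of a section has residue field $\kappa$, and therefore equals $M$.
\end{proof}

\begin{constr}\label{constr:composite}
Suppose $k$ is perfect, $M$ is inertia-free with residue field $k(\lambda)^{\perf}$, and $a\in\pone(k)$. Choose a hull $\kappa_a$ of $k(\lambda)$ for the valuation at $a$. Let $M_a$ be the unramified algebraic extension of $M$ with residue field $\kappa_a$, and let $\O'_a$ be its valuation ring over $\O_M$. We regard $M_a$ as a valued field by taking for $\O_{M_a}\subset\O'_a$ the preimage of $\O_{\kappa_a}$. A composite of Henselian valuations is Henselian, and $\Gal(M_a)\cong\Gal(\kappa_a)\cong\Gal(k)$. Thus $M_a$ is inertia-free with residue field $k$.
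\end{constr}

\subsubsection*{Joining two totally ramified extensions}
Suppose $F$ is a Henselian valued field with residue field $k$ and inertia group $I$. Let $I'$ be an open subgroup of $I$ that is normal in $\Gal(F)$, and set $D=\Gal(F)/I'$ and $J=I/I'$. The extension
\[
1\longrightarrow J\longrightarrow D\longrightarrow\Gal(k)\longrightarrow 1
\]
defines a finite \'etale gerbe $\D$ over $k$. Isomorphism classes of objects of $\D$ over a connected $k$--scheme $B$ correspond to $J$--conjugacy classes of continuous homomorphisms $\pi_1(B)\to D$ over $\Gal(k)$. The d\'evissage in the next proof is familiar from the theory of generic Galois extensions \cite{Saltman}; compare also \cite{GilleCovers,MoretBailly}.

\begin{lem}\label{lem:gerbe}
For every field extension $k'/k$, any two objects $\sigma_0,\sigma_1$ of $\D(k')$ are isomorphic to the fibers at $0$ and $1$ of an object of $\D(\Lambda_{k'})$.
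\end{lem}

\begin{proof}
Set $B=\Spec\Lambda_{k'}$, and let $Z\subset B$ consist of the two closed points. Let $J_1\subset J$ be the image of the wild inertia group. Then $J/J_1$ is abelian of order invertible in $k$, and $\Gal(k)$ acts on it through the cyclotomic character. It is therefore a product of Galois modules $\mu_m$. The group $J_1$ is trivial if $k$ has characteristic $0$, and is a $p$--group if $k$ has characteristic $p$. Let $J_1\supset J_2\supset\cdots\supset J_r=1$ be its Frattini series, and let $\D_j$ be the gerbe attached to $D/J_j$. We prove the assertion for $\D_j$ by induction on $j$.

Over $k'$, the object $\sigma_0$ identifies $\D_1$ with the classifying stack of a product of groups $\mu_m$. The assertion for $\D_1$ then follows from Kummer theory, because $\Lambda_{k'}^\times\to k'^\times\times k'^\times$ is surjective.

Suppose $\xi\in\D_j(B)$ has the required fibers. Its lifts to $\D_{j+1}$ form a gerbe on $B$, banded by a locally constant sheaf $\mathscr A$ of $\mathbb F_p$--vector spaces, and $\sigma_0,\sigma_1$ provide a lift over $Z$. An affine Noetherian scheme of characteristic $p$ has \'etale $p$--cohomological dimension at most $1$ \cite[Expos\'e X, Th\'eor\`eme 5.1]{SGA4}. Applied to $\mathscr A$, this shows that $\xi$ has a lift over $B$. Applied to the kernel of the restriction $\mathscr A\to\mathscr A|_Z$, it shows that $H^1(B,\mathscr A)\to H^1(Z,\mathscr A)$ is surjective. We may therefore twist the lift so that it has the prescribed restriction to $Z$.
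\end{proof}

\begin{prop}\label{prop:interpolation}
Suppose $F$ is a perfect Henselian valued field with perfect residue field $k$, and $L_0,L_1$ are finite extensions of $F$ with residue field $k$. There is a hull $M$ of $F(\lambda)$, for the Gauss valuation, such that $L_i$ admits an $F$--embedding of valued fields into the field $M_i$ of \textup{Construction~\ref{constr:composite}}, for $i=0,1$.
\end{prop}

\begin{proof}
Choose a finite Galois extension $N/F$ containing $L_0$ and $L_1$, and form $D$ and $J$ using $I'=I\cap\Gal(N)$. Thus $D$ acts on $N$. A hull of $L_i$ gives a section $\sigma_i\colon\Gal(k)\to D$ whose image fixes $L_i$. By Lemma~\ref{lem:gerbe}, there is a homomorphism $\sigma\colon\Gal(k(\lambda))\to D$ over $\Gal(k)$ that is unramified at $0$ and $1$, and whose fiber at $i$ is conjugate to $\sigma_i$.

Let $\Omega$ be the Henselization of $F(\lambda)$. Consider the natural homomorphisms
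\[
\alpha\colon\Gal(\Omega)\longrightarrow\Gal(F)\longrightarrow D,\qquad
\beta\colon\Gal(\Omega)\longrightarrow\Gal(k(\lambda)),
\]
which induce the same map to $\Gal(k)$. We claim that $\alpha(\ker\beta)=J$. Since $F$ is Henselian, the Gauss valuation extends uniquely to $\bar F(\lambda)$, so $\Gal(\Omega)\to\Gal(F)$ is surjective. Its kernel is the Galois group of the Henselization of $\bar F(\lambda)$, which $\beta$ maps onto $\Gal(\bar k(\lambda))$. Hence any lift to $\Gal(\Omega)$ of an element of $I$ can be corrected, by an element of this kernel, so as to lie in $\ker\beta$. This proves the claim.

By the claim, $\beta$ maps the closed subgroup
\[
\Delta=\{g\in\Gal(\Omega):\alpha(g)=\sigma\beta(g)\}
\]
onto $\Gal(k(\lambda))$. The residue field of the fixed field of $\Delta$ is therefore purely inseparable over $k(\lambda)$. Let $M$ be a hull of this fixed field; it is also a hull of $F(\lambda)$.

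On $\Gal(M_i)\subset\Delta$ we have $\alpha=\sigma\beta$. Now $\beta(\Gal(M_i))=\Gal(\kappa_i)$ lies in a decomposition group at $i$, so $\alpha(\Gal(M_i))$ lies in a conjugate of the image of $\sigma_i$. Thus $M_i$ contains a conjugate of $L_i$. The resulting embedding respects valuations because $F$ is Henselian.
\end{proof}

\subsection{Monomial valuations on the line}\label{ss:monomial}
Suppose $(K,v)$ is inertia-free with value group $\Gamma$ and residue field $k$. Write $\Cut(\Gamma)$ for the set of downward closed subsets of $\Gamma$. We topologize it as a closed subspace of the compact space $\{0,1\}^\Gamma$. Each $\gamma\in\Gamma$ determines two cuts, $\gamma^-=\{\delta:\delta<\gamma\}$ and $\gamma^+=\{\delta:\delta\leq\gamma\}$.

Let $\cc\in\Cut(\Gamma)$. As $\Gamma$ is divisible, there is a unique ordering of the group $\Gamma\oplus\Z\xi$, extending that of $\Gamma$, such that $\cc=\{\gamma:\gamma<\xi\}$. The formula
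\[
w_\cc\Bigl(\sum a_is^i\Bigr)=\min_i\bigl(v(a_i)+i\xi\bigr)
\]
defines a valuation on $K(s)$ with residue field $k$. Every extension $w$ of $v$ to $K(s)$ with $w(s)\notin\Gamma$ has this form. For a fixed $f\in K(s)^\times$, the sign of $w_\cc(f)$ depends on finitely many conditions $\gamma\in\cc$, so it is a locally constant function of $\cc$.

\begin{lem}\label{lem:connected}
A locally constant function $c$ on $\Cut(\Gamma)$ with $c(\gamma^-)=c(\gamma^+)$ for every $\gamma\in\Gamma$ is constant.
\end{lem}

\begin{proof}
By compactness, there are $\gamma_1<\dots<\gamma_m$ such that $c(\cc)$ depends only on the number of $\gamma_j$ lying in $\cc$. This number is $j-1$ for $\gamma_j^-$ and $j$ for $\gamma_j^+$.
\end{proof}

Recall that a valued field is \emph{defectless} if every finite extension of its Henselization has degree equal to the product of the ramification index and the residue degree. Inertia-free fields are defectless. The stability theorem \cite[Theorem 1.1]{Kuhlmann} says that a finitely generated valued extension of a defectless field is defectless, provided its transcendence degree is the sum of the residual transcendence degree and the rational rank of the quotient of value groups. In particular, $(K(s),w_\cc)$ is defectless.

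\begin{prop}\label{prop:open}
Suppose $L/K(s)$ is a finite extension, $w$ is an extension of $w_\cc$ to $L$ with residue field $k$, and $b_1,\dots,b_r\in L$ satisfy $w(b_j)>0$. For all $\cc'$ in a neighborhood of $\cc$, there is an extension $w'$ of $w_{\cc'}$ to $L$ with residue field $k$ such that $w'(b_j)>0$ for all $j$.
\end{prop}

\begin{proof}
The quotient $w(L^\times)/\Gamma$ is finitely generated of rank $1$. It is torsion-free because $\Gamma$ is divisible. Choose $u\in L$ whose value generates it. After replacing $u$ by $u^{-1}$ if necessary, we can write
\[
s=au^e(1+b_0),\qquad a\in K^\times,\quad e\geq 1,\quad w(b_0)>0.
\]
The restriction of $w$ to $K(u)$ is the monomial valuation attached to a cut $\dd$, and $\cc=v(a)+e\dd$. The finite extension $L/K(u)$ has ramification index and residue degree $1$. Since $K(u)$ is defectless, $L$ is contained in the Henselization of $K(u)$.

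Let $(\O,\m)$ be the valuation ring of $K(u)$. Its Henselization is a filtered union of local rings of standard \'etale neighborhoods. Hence there is an element $\theta$ of positive value in the Henselization with the following properties:
\begin{enumerate}
\item[(i)] $L\subset K(u)(\theta)$;
\item[(ii)] the minimal polynomial $f$ of $\theta$ lies in $\O[T]$, with $f(0)\in\m$ and $f'(0)\in\O^\times$;
\item[(iii)] for $0\leq j\leq r$ we have $b_j=P_j(\theta)/Q_j(\theta)$, where $P_j,Q_j\in\O[T]$, $P_j(0)\in\m$ and $Q_j(0)\in\O^\times$.
\end{enumerate}
The conditions on $f$, $P_j$ and $Q_j$ concern the signs of the values of finitely many elements of $K(u)$. They therefore hold for every cut $\dd'$ near $\dd$. For such $\dd'$, the polynomial $f$ has a root of positive value in the Henselization of $K(u)$ at $\dd'$, and this root defines an embedding of $L$ into that Henselization. The induced valuation $w'$ on $L$ has residue field $k$, and $w'(b_j)>0$ for $0\leq j\leq r$. In particular $w'(s)=v(a)+ew'(u)$, so $w'$ extends $w_{\cc'}$ for $\cc'=v(a)+e\dd'$. To conclude, note that $\dd'\mapsto v(a)+e\dd'$ is a homeomorphism of $\Cut(\Gamma)$.
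\end{proof}

\subsection{Approximation by rational curves}\label{ss:approximation}
In this subsection $k$ is a perfect field. We use the following form of Temkin's inseparable local uniformization theorem \cite[Theorem 1.3.2]{Temkin}. If $B$ is a finitely generated $k$--domain contained in a valuation ring of its fraction field, then there are a finite purely inseparable extension of that field and a model of it over $\Spec B$ on which the center of the valuation is a smooth point.

\begin{lem}\label{lem:arc}
Suppose $F$ is a valued field such that $\O_F$ contains $k$ and has residue field $k$. Let $B\subset\O_F$ be a finitely generated $k$--subalgebra and let $h\in B$ be non-zero. There is a $k$--homomorphism $B\to k[[t]]$ that lifts the reduction map $B\to k$ and does not kill $h$. In particular, a $k$--scheme of finite type with an $F$--point has a $k((t))$--point.
\end{lem}

\begin{proof}
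Temkin's theorem gives a smooth integral $k$--scheme $S$ dominating $\Spec B$, on which the valuation has a center $z$. The residue field of $z$ is purely inseparable over $k$, hence equal to $k$. The image of $h$ in $\widehat\O_{S,z}\cong k[[x_1,\dots,x_d]]$ is non-zero, and it remains so under a suitable substitution $x_j\mapsto t^{n_j}$ with $n_j\geq1$. For the last assertion, observe that an $F$--point is defined over some ring $B[1/h]$ as in the statement.
\end{proof}

\begin{lem}\label{lem:approximation}
Suppose $Y$ is a separated $k$--scheme of finite type, $V\subset\A^n_k$ is open, and $f\colon V\to Y$ is a morphism. For $i=0,1$, let $F_i$ be a valued field as in \textup{Lemma~\ref{lem:arc}}, and let $b_i\in V(F_i)$ be such that $f(b_i)\in Y(\O_{F_i})$. Then the reductions of $f(b_0)$ and $f(b_1)$ are directly $R$--equivalent in $Y(k)$.
\end{lem}

\begin{proof}
Choose $B\subset\O_{F_i}$ and $h$ such that $f(b_i)\in Y(B)$ and $b_i\in V(B[1/h])$. Using Lemma~\ref{lem:arc}, we may replace $F_i$ by $k((t))$ without changing the reduction of $f(b_i)$. Identify this field with the completion of $k(s)$ at $s=i$. The set of $b\in V(F_i)$ such that $f(b)$ is integral and has the same reduction as $f(b_i)$ is a non-empty open subset of $F_i^n$. By weak approximation, some $b\in k(s)^n$ lies in both of these subsets. Then $f(b)\in Y(k(s))$ is defined at $0$ and $1$ and takes the required values there.
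\end{proof}

\subsection{A formalism for specialization}
Fix a local ring $A$ with perfect residue field $k$, a separated $A$--scheme $X$ of finite presentation, and an $A$--group scheme $G$ acting on $X$. By an \emph{$A$--field} we mean a valued field $F$ together with a local homomorphism $A\to\O_F$, which need not be injective.

\begin{defn}
A \emph{parameterization} is an $A$--morphism $\varphi\colon V\to G$, where $V\subset\A^n_A$ is an open neighborhood of the zero section, such that $\varphi(0)=1$. For a field $F$ over $A$, write $E(F)\subset G(F)$ for the set of all $\varphi(b)$, where $\varphi\colon V\to G$ is a parameterization and $b\in V(F)$.
\end{defn}

Products and inverses of parameterizations are parameterizations, so $E(F)$ is a subgroup of $G(F)$. For the rest of this section we assume that the following two properties hold.
\begin{itemize}
\item[$\mathbf{P1}$] If $M$ is an inertia-free $A$--field with residue field $k$ or $k(\lambda)^{\perf}$, then $X(M)=E(M)\cdot X(\O_M)$.
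\item[$\mathbf{P2}$] If $M$ is an inertia-free $A$--field with residue field $k$, then two points of $X(\O_M)$ in the same $E(M)$--orbit have $R$--equivalent reductions.
\end{itemize}

\begin{defn}
Suppose $F$ is an $A$--field with residue field $k$, and $y\in X(F)$. A \emph{limit} of $y$ is a point $\bar x\in X(k)$, where $x\in X(\O_M)$ for some hull $M$ of $F$ and $y\in E(M)\cdot x$.
\end{defn}

Limits exist by Lemma~\ref{lem:hull} and $\mathbf{P1}$. If $y=\varphi(b)x$ as in the definition, then the coordinates of $b$ generate a finite extension $L/F$ with residue field $k$, and $x\in X(\O_L)$. We then say that the limit is \emph{attained over $L$}. Conversely, such a relation over a finite valued extension with residue field $k$ exhibits $\bar x$ as a limit, since a hull of $L$ is a hull of $F$.

\begin{lem}\label{lem:gauss}
Suppose $M$ is an inertia-free $A$--field with residue field $k(\lambda)^{\perf}$. Let $y\in X(M)$ and $a_0,a_1\in\pone(k)$. There are points $x_i\in X(\O_{M_{a_i}})$ such that $y\in E(M_{a_i})\cdot x_i$ for $i=0,1$, and such that $\bar x_0$ and $\bar x_1$ are $R$--equivalent.
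\end{lem}

\begin{proof}
By $\mathbf{P1}$ we may assume that $y\in X(\O_M)$. Its reduction is defined over a subfield $k(\mu)\subset k(\lambda)^{\perf}$. It is thus of the form $z(\mu)$, for a morphism $z\colon U\to X_k$ with $U\subset\A^1_k$ open. Applying $\mathbf{P1}$ to the $A$--field $\kappa_{a_i}$, we write
\[
z(\mu)=\varphi_i(b_i)\,z_i,\qquad b_i\in V_i(\kappa_{a_i}),\quad z_i\in X(\O_{\kappa_{a_i}}),
\]
for parameterizations $\varphi_i\colon V_i\to G$. The $k$--morphism
\[
(V_0)_k\times(V_1)_k\times U\longrightarrow X_k,\qquad(v_0,v_1,u)\longmapsto\varphi_0(v_0)^{-1}\varphi_1(v_1)^{-1}z(u)
\]
sends $(b_0,0,\mu)$ to $z_0$ and $(0,b_1,\mu)$ to $z_1$. By Lemma~\ref{lem:approximation}, $\bar z_0$ and $\bar z_1$ are $R$--equivalent.

Since $V_i$ is open in an affine space, $b_i$ lifts to a point $\tilde b_i\in V_i(\O'_{a_i})$. Set $x_i=\varphi_i(\tilde b_i)^{-1}y\in X(\O'_{a_i})$. Its image in $X(\kappa_{a_i})$ is $z_i$. By \eqref{eqn:composite}, $x_i$ lies in $X(\O_{M_{a_i}})$ and has reduction $\bar z_i$.
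\end{proof}

\begin{prop}\label{prop:unique}
If $F$ is an $A$--field with residue field $k$, then any two limits of a point $y\in X(F)$ are $R$--equivalent.
\end{prop}

\begin{proof}
Every hull of $F$ contains the perfect closure of the Henselization of $F$, so we may assume that $F$ is perfect and Henselian. For $i=0,1$, let $\bar y_i$ be a limit attained over a finite extension $L_i$, so that $y_i\in X(\O_{L_i})$ and $y\in E(L_i)\cdot y_i$. Let $M$ be given by Proposition~\ref{prop:interpolation}. Apply Lemma~\ref{lem:gauss} to $y\in X(M)$ with $a_0=0$ and $a_1=1$, obtaining points $x_i\in X(\O_{M_i})$. Through the embedding $L_i\to M_i$, the points $y_i$ and $x_i$ lie in the same $E(M_i)$--orbit, namely that of $y$. By $\mathbf{P2}$, $\bar y_i$ is $R$--equivalent to $\bar x_i$. Since $\bar x_0$ and $\bar x_1$ are $R$--equivalent, so are $\bar y_0$ and $\bar y_1$.
\end{proof}

\begin{thm}\label{thm:formal}
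Suppose $\mathbf{P1}$ and $\mathbf{P2}$ hold, and $K$ is an $A$--field with residue field $k$. Taking limits defines a map
\[
\spe\colon X(K)/R\longrightarrow X(k)/R,
\]
which sends the class of $x\in X(\O_K)$ to the class of $\bar x$.
\end{thm}

\begin{proof}
Proposition~\ref{prop:unique} gives a map $\spe\colon X(K)\to X(k)/R$ compatible with reduction. It remains to show that if $y\in X(K(s))$ is defined at $s=0$ and $s=\infty$, then $\spe(y(0))=\spe(y(\infty))$. Limits over a hull of $K$ are limits over $K$, so we may assume that $K$ is inertia-free. We use the notation of Section~\ref{ss:monomial}. For $\cc\in\Cut(\Gamma)$, let $c(\cc)\in X(k)/R$ be the class of the limits of $y$ with respect to $w_\cc$. It is well defined by Proposition~\ref{prop:unique}.

\smallskip\noindent\emph{The function $c$ is locally constant.}
Let $\bar x$ be a limit of $y$ at $w_\cc$, attained over a finite extension $(L,w)$. The point $x\in X(\O_L)$ factors through an affine open subset of $X$. Let $x_1,\dots,x_r\in\O_L$ be the values at $x$ of a set of $A$--algebra generators of its coordinate ring, and choose $c_j\in\O_K$ with $w(x_j-c_j)>0$. By Proposition~\ref{prop:open}, for $\cc'$ near $\cc$ there is an extension $w'$ of $w_{\cc'}$ to $L$ with residue field $k$ such that $w'(x_j-c_j)>0$ for all $j$. Then $x$ is integral for $w'$ and has the same reduction. The relation $y\in E(L)\cdot x$ does not involve the valuation, so $\bar x$ is also a limit of $y$ at $w_{\cc'}$.

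\smallskip\noindent\emph{We have $c(\gamma^-)=c(\gamma^+)$ for every $\gamma\in\Gamma$.}
Choose $a\in K$ of value $\gamma$ and set $\lambda=s/a$. Let $M$ be a hull of $K(\lambda)=K(s)$ for the Gauss valuation in $\lambda$. Then $M_0$ is a hull for $w_{\gamma^+}$ and $M_\infty$ is a hull for $w_{\gamma^-}$. The equality follows from Lemma~\ref{lem:gauss}.

\smallskip\noindent\emph{We have $c(\Gamma)=\spe(y(0))$ and $c(\emptyset)=\spe(y(\infty))$.}
The valuation $w_\Gamma$ is the composite of the $s$--adic valuation with $v$. By $\mathbf{P1}$, write $y(0)=gx$ with $g\in E(K)$ and $x\in X(\O_K)$. By \eqref{eqn:composite}, $g^{-1}y$ is integral for $w_\Gamma$ and has reduction $\bar x$. This gives the first equality, and replacing $s$ by $s^{-1}$ gives the second.

\smallskip
By Lemma~\ref{lem:connected}, the function $c$ is constant, and the theorem follows.
\end{proof}

\section{Homogeneous spaces over inertia-free fields}\label{sec:homogeneous}
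Here we verify $\mathbf{P1}$ and $\mathbf{P2}$ for homogeneous spaces. Section~\ref{ss:groups} treats the group itself, and Section~\ref{ss:torsors} treats torsors under the stabilizer and assembles the results. Throughout, $A=k$ is a perfect field and $G$ is a connected linear $k$--group.

\subsection{Linear groups: recollections}\label{ss:groups}
A \emph{homogeneous space} under $G$ is a smooth $k$--variety $X$ with a $G$--action such that $G(\bar k)$ is transitive on $X(\bar k)$. We need the following theorem of Florence \cite{Florence}, which applies in particular to torsors.

\begin{thm}[Florence]\label{thm:florence}
If a homogeneous space under a connected linear group over a perfect field $\kappa$ has a $\kappa((t))$--point, then it has a $\kappa$--point.
\end{thm}

The next two lemmas are variants of standard facts. We include proofs in order to keep track of separability and of the field of definition.

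\begin{lem}\label{lem:parameterization}
There is a parameterization $\psi\colon V\to G$ that is smooth at $0$.
\end{lem}

\begin{proof}
It suffices to find a rational map $\A^n_k\dashrightarrow G$ that is defined and smooth at some $k$--point, since we can then translate in the source and in the target. The unipotent radical of $G$ is split, so as a variety $G$ is the product of an affine space and a reductive group. We may therefore assume that $G$ is reductive. Recall that a torus over any field is the quotient of a quasi-trivial torus by a subtorus, and that quasi-trivial tori are open in affine spaces.

If $k$ is finite, then $G$ is quasi-split, and we apply this remark to the torus in the big cell $U^-\times T\times U$. If $k$ is infinite, we use that $G$ is birational to the tautological torus over its variety of maximal tori, and that the latter variety is rational \cite[Expos\'e XIV, \S 6]{SGA3}. Applying the remark to the generic torus gives a dominant separable rational map $\A^n_k\dashrightarrow G$. Its smooth locus has a $k$--point.
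\end{proof}

\begin{lem}\label{lem:iwasawa}
If $M$ is an inertia-free $k$--field whose residue field $\kappa$ is $k$ or $k(\lambda)^{\perf}$, then $G(M)=E(M)\cdot G(\O_M)$.
\end{lem}

\begin{proof}
Let $P$ be a minimal parabolic $k$--subgroup of $G$. We have $(P\backslash G)(M)=(P\backslash G)(\O_M)$ by properness. The map $G(\kappa)\to(P\backslash G)(\kappa)$ is surjective \cite[Th\'eor\`eme 4.13]{BorelTits}, and by Hensel's lemma the same is true over $\O_M$. Hence $G(M)=P(M)\cdot G(\O_M)$.

Let $S\subset P$ be the subgroup generated by the unipotent radical of $P$ and a maximal split torus. It is a normal split solvable subgroup, and $L=P/S$ is an anisotropic reductive group. Since $k$ is perfect, $L$ has a compactification whose boundary has no $k$--point \cite[Th\'eor\`eme 8.2]{BorelTits}. This boundary is proper, so it has no point over a rational function field in one variable, and hence no $\kappa$--point. The valuative criterion now gives $L(M)=L(\O_M)$. Torsors under $S$ over a local ring are trivial, so $P(\O_M)\to L(\O_M)$ is surjective, and $P(M)=S(M)\cdot P(\O_M)$. Finally, $S$ is isomorphic to an open subset of an affine space over $k$, so $S(M)\subset E(M)$.
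\end{proof}

\subsection{Torsors and integral points}\label{ss:torsors}
The next lemma extends to inertia-free fields a result of \cite{Florence} on Puiseux series.

\begin{lem}\label{lem:constant}
Suppose $M$ is inertia-free and $\kappa\subset\O_M$ is a subfield mapping isomorphically onto the residue field. For every linear $\kappa$--group $H$, the map $H^1(\kappa,H)\to H^1(M,H)$ is surjective.
\end{lem}

\begin{proof}
The inclusion $\kappa\subset M$ identifies $\Gal(M)$ with $\Gal(\kappa)$, so the assertion holds if $H$ is finite.

Let $C$ be either a torus or a connected commutative unipotent group over $\kappa$. We claim that $H^1(\kappa,C)\to H^1(M,C)$ is surjective and that $H^2(\kappa,C)\to H^2(M,C)$ is injective. In the unipotent case $C$ is split and all four groups vanish. In the case of a torus, $C(\bar M)/C(\bar\kappa)$ is a $\Q$--vector space, because $\bar M^\times/\bar\kappa^\times$ is divisible and torsion-free. Its higher Galois cohomology vanishes, and the claim follows.

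Now suppose that such a group $C$ is normal in $H$, and that the lemma holds for $H/C$. Let $\xi\in H^1(M,H)$. Its image in $H^1(M,H/C)$ is represented by a cocycle $c$ over $\kappa$. The obstruction to lifting $c$ to $H$ lies in $H^2(\kappa,{}_cC)$ and vanishes over $M$, so by the claim $c$ lifts to a cocycle $c'$ over $\kappa$. The class $\xi$ is obtained from $c'$ by twisting by an element of $H^1(M,{}_cC)$; see \cite[I \S\S 5.5--5.6]{Serre}. By the claim this element comes from $\kappa$, and hence so does $\xi$. By induction, the lemma holds whenever the identity component of $H$ is nilpotent.

In general, let $N\subset H$ be the normalizer of a maximal torus. Its identity component is a Cartan subgroup, and so is nilpotent. Every twisted form of $H$ has a maximal torus, and maximal tori are geometrically conjugate. Thus $H^1(M,N)\to H^1(M,H)$ is surjective, and the lemma for $N$ implies the lemma for $H$.
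\end{proof}

\begin{prop}\label{prop:axioms}
Suppose $X$ is a homogeneous space under $G$ with smooth stabilizers and with $X(k)\neq\emptyset$. Then $\mathbf{P1}$ and $\mathbf{P2}$ hold. Moreover, if $M$ is an inertia-free $k$--field with residue field $k$, then $X(M)=E(M)\cdot X(k)$.
\end{prop}

\begin{proof}
Write $X=G/H$. Let $M$ be as in $\mathbf{P1}$, with residue field $\kappa$. We can embed $\kappa$ in $\O_M$ over $k$: if $\kappa=k(\lambda)^{\perf}$, lift $\lambda$ and use that $M$ is perfect. Let $y\in X(M)$. By Lemma~\ref{lem:constant}, the fiber of $G\to X$ over $y$ is the base change of an $H$--torsor $T$ over $\kappa$. The $G$--torsor induced from $T$ has an $M$--point. By Lemma~\ref{lem:arc}, applied over $\kappa$, and Theorem~\ref{thm:florence}, it is trivial. Therefore $T$ is the fiber over a point $x\in X(\kappa)\subset X(\O_M)$, and $y\in G(M)\cdot x$. Lemma~\ref{lem:iwasawa} now gives $\mathbf{P1}$.

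Next, let $M$ have residue field $k$, and let $x\in X(\O_M)$. With $\psi$ as in Lemma~\ref{lem:parameterization}, the morphism $v\mapsto\psi(v)\bar x$ is smooth at $0$, because the stabilizer of $\bar x$ is smooth. Hensel's lemma shows that $x\in E(M)\cdot\bar x$. Together with $\mathbf{P1}$, this proves the last assertion.

Finally, suppose $x'\in X(\O_M)$ lies in $E(M)\cdot x$. By the previous paragraph, $x'=\varphi(b)\bar x$ for a parameterization $\varphi\colon V\to G$ and some $b\in V(M)$. Apply Lemma~\ref{lem:approximation} to the morphism $v\mapsto\varphi(v)\bar x$ and the points $0$ and $b$. It shows that $\bar x$ and $\bar x'$ are $R$--equivalent, which is $\mathbf{P2}$.
\end{proof}

\section{Applications}\label{sec:applications}
We now prove the results stated in the introduction. Section~\ref{ss:compactifications} concerns homogeneous spaces and their smooth projective models. Section~\ref{ss:finite} concerns finite groups and Noether's problem.

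\subsection{Specialization and compactifications for homogeneous spaces}\label{ss:compactifications}
In this subsection $k$ is a perfect field and $X$ is a homogeneous space, with smooth stabilizers, under a connected linear $k$--group $G$.

\begin{thm}\label{thm:homogeneoussp}
Suppose $K$ is a valued field such that $\O_K$ contains $k$ and has residue field $k$. There is a map $\spe\colon X(K)/R\to X(k)/R$ compatible with reduction on $X(\O_K)$. In particular, $X(k)/R\to X(K)/R$ is injective.
\end{thm}

\begin{proof}
If $X(k)$ is empty, then so is $X(K)$, by Lemma~\ref{lem:arc} and Theorem~\ref{thm:florence}. Otherwise, apply Theorem~\ref{thm:formal} and Proposition~\ref{prop:axioms}.
\end{proof}

To pass to projective models, we use special cases of two theorems of Koll\'ar \cite[Theorems 23 and 2]{KollarSpec}; see also \cite{KollarLocal}.

\begin{thm}[Koll\'ar]\label{thm:kollar}
Suppose $Y$ is a smooth projective separably rationally connected $k$--variety, and set $K=k((t))$.
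\begin{enumerate}
\item[(i)] Any two $R$--equivalent points of $Y(K)$ are directly $R$--equivalent.
\item[(ii)] Reduction induces a bijection $Y(K)/R\to Y(k)/R$.
\end{enumerate}
\end{thm}

This applies to every smooth projective variety birational to $X$. Indeed, $G_{\bar k}$ is rational and its orbit maps to $X_{\bar k}$ are smooth, so $X_{\bar k}$ is separably unirational.

\begin{thm}\label{thm:compactification}
If $X^c$ is a smooth projective compactification of $X$, then
\[
X(k)/R\longrightarrow X^c(k)/R
\]
is a bijection. Moreover, every point of $X^c(k)$ is directly $R$--equivalent to a point of $X(k)$.
\end{thm}

\begin{proof}
Suppose $x,x'\in X(k)$ are $R$--equivalent in $X^c$. By Theorem~\ref{thm:kollar}(i), they are joined by a single rational curve over $k((t))$. Both points lie in $X$, so this curve is a direct $R$--equivalence in $X(k((t)))$. By Theorem~\ref{thm:homogeneoussp}, $x$ and $x'$ are $R$--equivalent in $X(k)$.

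Now let $z\in X^c(k)$. Since $X^c$ is smooth, there is an arc $y\in X^c(k[[t]])$ through $z$ whose generic point lies in $X$. By Theorem~\ref{thm:florence}, $X(k)\neq\emptyset$. Let $M$ be a hull of $k((t))$. Proposition~\ref{prop:axioms} gives $y=\varphi(b)x$, with $x\in X(k)$, $\varphi\colon V\to G$ a parameterization, and $b\in V(M)$. Apply Lemma~\ref{lem:approximation} to the morphism $V\to X^c$, $v\mapsto\varphi(v)x$, and the points $0$ and $b$. It shows that $x$ and $z$ are directly $R$--equivalent.
\end{proof}

\begin{cor}\label{cor:laurent}
If $X$ has a smooth projective compactification, then the map $X(k)/R\to X(k((t)))/R$ is a bijection.
\end{cor}

\begin{proof}
Set $K=k((t))$ and consider the maps
\[
X(k)/R\longrightarrow X(K)/R\longrightarrow X^c(K)/R\longrightarrow X^c(k)/R.
\]
The last two are injective by Theorem~\ref{thm:kollar}, and the composite is bijective by Theorem~\ref{thm:compactification}.
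\end{proof}

Over an infinite field, the same arguments give a moving lemma for chains of rational curves on any smooth projective model.

\begin{cor}
Suppose $k$ is infinite and $Y$ is a smooth projective $k$--variety birational to $X$. For every dense open subset $U\subset Y$, the map $U(k)/R\to Y(k)/R$ is a bijection.
\end{cor}

\begin{proof}
Choose a dense open subset $U_0\subset U$ that is identified with an open subset of $X$. The map $U_0(k)/R\to X(k)/R$ is injective, as in \cite[Proposition 3.5]{Pirani}. Indeed, let $\psi\colon V\to G$ be as in Lemma~\ref{lem:parameterization}. Given a chain in $X$ with ends in $U_0$, translation by $\psi(v)$, for a general $v\in V(k)$, moves all of its vertices into $U_0$. The line from $0$ to $v$ joins each end to its translate. The first paragraph of the proof of Theorem~\ref{thm:compactification} then shows that $U_0(k)/R\to Y(k)/R$ is injective.

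Let $z\in Y(k)$, and choose an arc $y$ through $z$ with generic point in $U_0$. As before, write $y=\varphi(b)x$ with $x\in X(k)$. The open set $V'$ of those $v$ with $\varphi(v)x\in U_0$ contains $b$, so it is non-empty and has a $k$--point. Lemma~\ref{lem:approximation}, applied to $V'\to Y$, shows that $z$ is directly $R$--equivalent to a point of $U_0(k)$. Hence $U_0(k)/R$ surjects onto both $U(k)/R$ and $Y(k)/R$, and the result follows.
\end{proof}

For a proper $k$--variety $Y$ and a finitely generated separable extension $F/k$, Asok and Morel identify $\pi_0^{\A^1}(Y)(F)$ with $Y(F)/R$ \cite[Theorem 2.4.3]{AsokMorel}. We can thus describe the $\A^1$--connected components of a compactified classifying variety in terms of torsors.

\begin{cor}
Suppose $k$ has characteristic $0$, $H\subset GL_n$ is a linear $k$--group, and $Y$ is a smooth projective compactification of $GL_n/H$. For every finitely generated field extension $F/k$, there is a natural bijection
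\[
H^1(F,H)/R\cong\pi_0^{\A^1}(Y)(F).
\]
\end{cor}

\begin{proof}
Use \eqref{eqn:torsors} and Theorem~\ref{thm:compactification} over $F$.
\end{proof}

\subsection{Finite groups and Noether's problem}\label{ss:finite}
Let $H$ be a finite group, so that $H^1(F,H)$ is the set of conjugacy classes of continuous homomorphisms $\Gal(F)\to H$. The morphism $\Spec\Lambda_{F^{\perf}}\to\Spec\Lambda_F$ is a universal homeomorphism, so it does not change the category of finite \'etale covers. Consequently,
\begin{equation}\label{eqn:perfection}
H^1(F,H)/R=H^1(F^{\perf},H)/R.
\end{equation}
If $K$ is a valued field with Henselization $K^h$ and residue field $k$, then $\Gal(K^h)\to\Gal(k)$ has a continuous section, by Lemma~\ref{lem:hull}.

\begin{thm}\label{thm:finite}
Suppose $K$ is a valued field with residue field $k$, and $\sigma\colon\Gal(k)\to\Gal(K^h)\subset\Gal(K)$ is a continuous section. The rule $\rho\mapsto\rho\circ\sigma$ induces a map
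\[
\spe\colon H^1(K,H)/R\longrightarrow H^1(k,H)/R.
\]
This map is independent of $\sigma$ and is compatible with reduction of torsors over $\O_K$. If $\O_K$ is Henselian and contains a field, then $\spe$ is a bijection.
\end{thm}

\begin{proof}
The restriction of $\rho\colon\Gal(K)\to H$ to $\Gal(K^h)$ factors through a quotient $D$ as in Section~\ref{ss:hulls}, and so defines a morphism of $k$--stacks $\D\to BH$. Sections $\sigma$ give objects of $\D(k)$. By Lemma~\ref{lem:gerbe}, the $R$--equivalence class of $\rho\circ\sigma$ does not depend on $\sigma$. Compatibility with reduction is clear.

We next show that this class depends only on the $R$--equivalence class of $\rho$. By \eqref{eqn:perfection}, we may replace $K$ by a hull. Take $A=\O_K$, embed $H$ in $G=GL_{n,A}$ by the regular representation, and let $X=G/H$. This is a smooth affine $A$--scheme. As $G$ is open in an affine space, $E(M)=GL_n(M)$ for every $A$--field $M$. If $M$ is inertia-free with residue field $\kappa$, then both maps
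\[
H^1(M,H)\longleftarrow H^1(\O_M,H)\longrightarrow H^1(\kappa,H)
\]
are bijections. Thus every $GL_n(M)$--orbit in $X(M)$ meets $X(\O_M)$, and two integral points in the same orbit have reductions in the same $GL_n(\kappa)$--orbit. This proves $\mathbf{P1}$ and $\mathbf{P2}$. Under \eqref{eqn:torsors}, the map given by Theorem~\ref{thm:formal} is $\rho\mapsto\rho\circ\sigma$.

Finally, suppose $\O_K$ is Henselian and contains a field. By \eqref{eqn:perfection} we may assume that $K$ is perfect. A maximal subfield of $\O_K$ is then perfect, and by Hensel's lemma it maps isomorphically onto $k$. The resulting map $H^1(k,H)/R\to H^1(K,H)/R$ is a section of $\spe$, so it is enough to prove that it is surjective. Given $\rho$, form $\D\to BH$ as above. The projection $\Gal(K)\to D$ is an object of $\D(K)$ mapping to $\rho$. By Lemma~\ref{lem:gerbe} with $k'=K$, it is joined over $\Lambda_K$ to the base change of $\sigma\in\D(k)$. Hence $\rho$ is $R$--equivalent to the base change of $\rho\circ\sigma$.
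\end{proof}

\begin{cor}\label{cor:noether}
Suppose $K$ is a valued field with residue field $k$. If $H^1(L,H)/R$ is a single point for every field extension $L/K$, then $H^1(F,H)/R$ is a single point for every field extension $F/k$. The hypothesis holds if $K$ is infinite and $K(H)$ is retract rational over $K$.
\end{cor}

\begin{proof}
Given $F/k$, choose a Henselian valued extension $L/K$ with residue field $F$. Any two $H$--torsors over $F$ lift to $\O_L$. The lifts are $R$--equivalent over $L$, so the given torsors are $R$--equivalent by Theorem~\ref{thm:finite}.

If $K$ is infinite and $K(H)$ is retract rational, then $H$ has a generic Galois extension over $K$, by Saltman \cite{Saltman,SaltmanRetract}. This is an $H$--torsor over an open subset of an affine space such that every $H$--torsor over every extension $L/K$ is its fiber at some $L$--point. Restricting it to the line through two such points gives the last assertion.
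\end{proof}

The first assertion of Theorem~\ref{thmintro:noether} follows by taking $K=\Q$, with the trivial valuation and with each $p$--adic valuation. The second follows by taking $K=\mathbb C$, valued by means of a field isomorphism $\mathbb C\cong\overline{\Q}_p$.

\end{document}
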